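\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\SL}{{\mathrm{SL}_2(\C)}}
\newcommand{\PSL}{{\mathrm{PSL}_2(\C)}}
\newcommand{\SU}{{\mathrm{SU}(2)}}
\newcommand{\SO}{{\mathrm{SO}(3)}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\tf}{\mathfrak t}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\PP}{\mathrm P}

\begin{document}

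\title{Zariski dense representations of knot groups in all semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the group of every non-trivial knot in $S^3$ has a Zariski dense
representation in every connected complex reductive group.
For a semisimple group of adjoint type, the same holds for every Dehn surgery
whose slope is non-zero and sufficiently small.
It follows that every non-trivial knot group maps onto infinitely many finite
simple groups of each Chevalley type.
We also obtain dense representations in compact groups for several classes of
knots, one of which is described by bifurcation points and the non-acyclic
Reidemeister torsion.
\end{abstract}

\maketitle

\section{Introduction}

One way to find representations of a knot group is to deform a representation
with small image. The classical case is a bifurcation point of the
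$\SL$-character variety. At a simple root of the Alexander polynomial, a curve of
irreducible characters leaves the abelian ones, see Frohman and Klassen~\cite{FK}
and Heusener, Porti and Su\'arez~\cite{HPS}. Yamaguchi~\cite{Y} computed the limit
of the non-acyclic Reidemeister torsion at such a point, and deduced that
regularity with respect to the longitude persists there.
This construction gives nothing when the Alexander polynomial is trivial.
The existence of irreducible $\SL$-representations for \emph{every} non-trivial
knot is a theorem of Kronheimer and Mrowka~\cite{KM}, who proved that each
surgery of slope $|r|\le 2$ has a non-cyclic $\SU$-representation.
It implies that the $A$-polynomial detects the unknot, see Boyer and
Zhang~\cite{BZ} and Dunfield and Garoufalidis~\cite{DG}.

For a group $G$ of higher rank, one should ask for representations with
Zariski dense image, since irreducible ones already arise by composing with a
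homomorphism $\SL\to G$. Deformations of reducible representations in
$\mathrm{SL}_n(\C)$ were constructed under hypotheses on ordinary or twisted
Alexander polynomials, see Heusener and Medjerab~\cite{HM} and Heusener and
Porti~\cite{HP}. For hyperbolic knots, Menal-Ferrer and Porti~\cite{MP1,MP2}
described the $\mathrm{SL}_n(\C)$-character variety near the symmetric powers of
the holonomy. Ishibashi and Mizuno~\cite{IM} study the adjoint torsion for general
semisimple groups. Frohman~\cite{Fr} and Frohman and Nicas~\cite{FN} used the
Alexander polynomial to find irreducible $\mathrm{SU}(n)$-representations.
Daemi, Iida and Scaduto~\cite{DIS} found non-abelian
$\mathrm{SU}(3)$-representations with prescribed meridian for all non-trivial knots.

We will settle the existence problem over $\C$ for all knots in $S^3$ and all groups.
\emph{If $K$ is a non-trivial knot and $G$ is a connected complex semisimple group
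of adjoint type, then every surgery on $K$ of sufficiently small non-zero slope
has a Zariski dense representation in $G$} (Theorem~\ref{thm:main}).
Hence the knot group has a Zariski dense representation in every connected
complex reductive group (Corollary~\ref{cor:reductive}).
It also has infinitely many finite simple quotients of each Chevalley type. For
instance, it maps onto $E_8(\F_p)$ for a set of primes $p$ of positive density
(Corollary~\ref{cor:finite}). These two corollaries hold for all links other
than the unknot and the Hopf link.

All our representations come from deformations out of the principal $\PSL$ in $G$.
For hyperbolic knots and torus knots we move the longitude until it generates a
maximal torus. The hyperbolic case rests on the cohomology computation of
Menal-Ferrer and Porti. The idea of deforming the principal homomorphism, and of
deducing finite simple quotients, was used for Fuchsian groups by Larsen and
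Lubotzky~\cite{LL} and by Larsen, Lubotzky and Marion~\cite{LLM}.
As for the $A$-polynomial, the essential case is a satellite of winding number zero
with unknotted pattern. Such a knot has no bifurcation point, and we have no
control of the twisted cohomology at the representations supplied by gauge theory.
We show that these representations can nevertheless be bent along the companion
torus, in the sense of Johnson and Millson~\cite{JM}, so that they become dense in
the compact form of $G$.

We do not know whether the theorem holds for compact groups and all knots.
Our proof reduces this question to hyperbolic knots. We answer it for knots with a
suitable bifurcation point on the unit circle, by carrying the computation
of~\cite{Y} over to higher symmetric powers.

Section~\ref{sec:prelim} collects the known results that we use.
In Section~\ref{sec:main} we construct the two kinds of deformations, in
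Subsections~\ref{sec:regular} and~\ref{sec:bending}, and then state and prove the
main theorem. Compact groups and bifurcation points are treated in
Section~\ref{sec:compact}, and finite quotients and links in
Section~\ref{sec:finite}.

\section{Preliminary}\label{sec:prelim}

For a knot $K\subset S^3$, we write $M_K$ for its exterior and $\Gamma_K$ for
$\pi_1(M_K)$. The meridian and the preferred longitude are denoted by $\mu$ and
$\lambda$. Recall that $M_K$ is aspherical, that $\mu$ normally generates
$\Gamma_K$, and that $\lambda$ lies in the second derived subgroup of $\Gamma_K$.

\subsection{Review on principal homomorphisms}\label{sec:principal}

Unless stated otherwise, $G$ is a non-trivial connected complex semisimple group of
adjoint type, of rank $n$ and with Lie algebra $\g$. It need not be simple.
Let $V_m$ be the $\PSL$-module of binary forms of degree $2m$.
By Kostant~\cite{Ko}, there is an embedding $\iota\colon\PSL\to G$, called the
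\emph{principal homomorphism}, under which
\begin{equation}\label{eq:exponents}
\g\cong V_{m_1}\oplus\dots\oplus V_{m_n},\qquad m_i\ge1 .
\end{equation}
The integers $m_i$ are the \emph{exponents} of $G$.
The zero weight space $\tf$ in \eqref{eq:exponents} is the Lie algebra of a
maximal torus $T$, and $\iota$ maps the upper triangular matrices into a Borel
subgroup containing $T$. We choose a compact real form $G_c\subset G$ containing
$\iota(\SO)$. Then $T_c=T\cap G_c$ is a maximal torus of $G_c$. We denote its Lie
algebra by $\tf_c$. The kernel $\Lambda$ of $\exp\colon\tf\to T$ is a lattice
in $\tf_c$.

If $\gamma\in\PSL$ has infinite order, then its fixed vectors in $V_m$ form the
line spanned by $Q_\gamma^m$. Here $Q_\gamma$ is the quadratic form whose zeros are
the fixed points of $\gamma$ in $\C P^1$. In particular the fixed space of
$\Ad\iota(\gamma)$ has dimension $n$, and it meets every non-zero submodule of
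$\g$ non-trivially.

A representation in $G$ is called \emph{dense} if its image is Zariski dense.
For a representation in $G_c$, this is equivalent to density in $G_c$ for the
usual topology.

\begin{lemma}[A'Campo--Burger~\cite{AB}]\label{lem:open}
For a finitely generated group $\Gamma$, the dense representations form an open
subset of $\Hom(\Gamma,G)$.
\end{lemma}

\begin{remark}\label{rem:so3}
A proper closed subgroup of $\SO$ is either conjugate into $\mathrm O(2)$ or
isomorphic to $A_4$, $S_4$ or $A_5$. Since $\mathrm O(2)$ is metabelian, a
representation $\Gamma_K\to\SO$ under which $\lambda$ has infinite order has dense
image.
\end{remark}

\subsection{Review on regular representations}

We use the following form of Porti's $\lambda$-regularity~\cite{Po}.

\begin{definition}
A representation $\rho\colon\Gamma_K\to\SL$ is \emph{$(\lambda,m)$-regular} if its
image is Zariski dense, $\rho(\lambda)$ has infinite order, and the restriction
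\[
H^1(M_K;V_m)\to H^1(\lambda;V_m)
\]
is injective, where the coefficients are twisted by $\rho$.
We say that $\rho$ is \emph{$G$-regular} if it is $(\lambda,m)$-regular for every
exponent $m$ of $G$.
\end{definition}

As $V_m$ is self-dual, the injectivity is equivalent to the surjectivity of
$H_1(\lambda;V_m)\to H_1(M_K;V_m)$.

\begin{lemma}\label{lem:cohomology}
If $\rho$ is $(\lambda,m)$-regular, then $H^0(\partial M_K;V_m)$ has dimension one,
and the restrictions
\[
H^1(M_K;V_m)\to H^1(\lambda;V_m),\qquad H^2(M_K;V_m)\to H^2(\partial M_K;V_m)
\]
are isomorphisms.
\end{lemma}

\begin{proof}
The matrix $\rho(\mu)$ commutes with $\rho(\lambda)$, so it fixes
$Q_{\rho(\lambda)}$. Hence $H^0(\partial M_K;V_m)$ has dimension one, and by
duality so has $H^2(\partial M_K;V_m)$. Since $\rho$ is Zariski dense, the groups
$H^0(M_K;V_m)$ and $H^3(M_K,\partial M_K;V_m)$ vanish. Thus the second restriction
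is onto, and $\chi(M_K)=0$ gives
\[
1\le\dim H^2(M_K;V_m)=\dim H^1(M_K;V_m)\le\dim H^1(\lambda;V_m)=1.\qedhere
\]
\end{proof}

\begin{theorem}[Menal-Ferrer--Porti~\cite{MP1}, {\cite[Section 4]{MP3}}]
\label{thm:MP}
Let $K$ be a hyperbolic knot and $\rho$ a lift to $\SL$ of the holonomy of the
complete structure. For every $m\ge1$, the group $H_1(M_K;V_m)$ is generated by the
class of $Q_{\rho(\lambda)}^m\otimes\lambda$. In particular $\rho$ is
$(\lambda,m)$-regular for every $m\ge1$.
\end{theorem}

\subsection{Review on satellite knots and $\SU$-representations}\label{sec:satellite}

By Thurston~\cite{Th}, a non-trivial knot is a torus knot, a hyperbolic knot or a
satellite knot. In the last case $K$ lies in a solid torus $N$ whose core $J$ is a
non-trivial knot, in such a way that $K$ is neither contained in a ball in $N$ nor
isotopic to $J$ in $N$. We have
\[
\Gamma_K=A*_CB,\qquad A=\pi_1(N\setminus K),\quad B=\Gamma_J,\quad
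C=\langle\mu_J,\lambda_J\rangle\cong\Z^2 .
\]
The group $A$ is normally generated by $\mu$ and $\lambda_J$, and these two
elements form a basis of its abelianization. If $w$ is the winding number of $K$
in $N$, then
\begin{equation}\label{eq:homology}
[\mu_J]=w[\mu],\qquad[\lambda]=w[\lambda_J]\qquad\text{in }H_1(N\setminus K;\Z).
\end{equation}

Let $K_0$ be the image of $K$ under an unknotted embedding of $N$ which preserves
the preferred longitude. We call $K_0$ the \emph{pattern knot}. Abelianizing $B$
gives an epimorphism
\begin{equation}\label{eq:pinch}
\Gamma_K\to\Gamma_{K_0}=A/\langle\!\langle\lambda_J\rangle\!\rangle .
\end{equation}
It preserves the meridian and the longitude, and it is not injective.

Schubert~\cite{Sc} proved the genus formula $g(K)=|w|\,g(J)+g_N$. Here $g_N$ is the
least genus of a connected oriented surface in $N$ bounded by $K$ and $|w|$
parallel copies of $\lambda_J$. If $|w|=1$, then $g_N>0$ because $K$ is not a core
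of $N$. Therefore
\begin{equation}\label{eq:genus}
g(K_0)\le g(K),\qquad\text{and}\qquad g(J)<g(K)\ \text{ if }w\ne0 .
\end{equation}

A knot group maps onto only finitely many knot groups, by Agol and Liu~\cite{AL}.
Knot groups are residually finite, see Hempel~\cite{He}, and hence Hopfian.
These facts give the next lemma.

\begin{lemma}\label{lem:chain}
There is no infinite sequence $\Gamma_{K_1}\to\Gamma_{K_2}\to\cdots$ of
non-injective epimorphisms of knot groups.
\end{lemma}

We need one result from gauge theory. Building on~\cite{KM}, Zentner showed that the
image of the $\SU$-representations of a non-trivial knot in the cut-open pillowcase
contains a homologically non-trivial closed curve. The following statement is an
immediate consequence.

\begin{theorem}[Zentner~{\cite[Theorem 7.1]{Ze}}]\label{thm:Zentner}
If $K$ is non-trivial, then for every $\beta\in\R$ there is a representation
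$\Gamma_K\to\SU$ which sends $\mu$ to a diagonal matrix and $\lambda$ to
$\operatorname{diag}(e^{i\beta},e^{-i\beta})$.
\end{theorem}

\section{Dense representations of knot groups}\label{sec:main}

In this section $H$ stands for either $G$ or $G_c$. We put $T_H=T\cap H$ and denote
its Lie algebra by $\tf_H$. Slopes $p/q$ are written in lowest terms with $q>0$.
Note that $0<|p/q|<\epsilon$ implies $q>1/\epsilon$.

\begin{definition}
A knot $K$ has \emph{property $\PP(H)$} if there is $\epsilon>0$ such that, for
every slope with $0<|p/q|<\epsilon$, there is a dense representation
$\rho\colon\Gamma_K\to H$ satisfying
\[
\rho(\mu^p\lambda^q)=1\qquad\text{and}\qquad\rho(\mu),\,\rho(\lambda)\in T_H .
\]
\end{definition}

Property $\PP(G_c)$ implies property $\PP(G)$.

\subsection{On the existence of dense representations near a regular representation}
\label{sec:regular}

We first show that property $\PP(H)$ follows as soon as the longitude can be moved
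freely near a principal representation.

\begin{proposition}\label{prop:section}
Let $\rho\colon\Gamma_K\to\PSL$ be a Zariski dense representation such that
$\rho(\lambda)$ is either parabolic or elliptic of infinite order, and suppose that
$\rho_0=\iota\circ\rho$ has values in $H$. Assume that there is a $C^1$ map $s$ from
a neighbourhood of $\rho_0(\lambda)$ in $H$ to $\Hom(\Gamma_K,H)$ with
\[
s(g)(\lambda)=g,\qquad s(\rho_0(\lambda))=\rho_0 .
\]
Then $K$ has property $\PP(H)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:section}]
We call $X\in\tf_c$ \emph{generic} if $\exp X$ generates a dense subgroup of $T_c$.
Generic elements are dense in $\tf_c$, and no root vanishes on them.

There is a sequence $g_k\to\rho_0(\lambda)$ in which each $g_k$ is conjugate in $H$
to the exponential of a generic element. This is clear in the elliptic case.
In the parabolic case $H=G$, and after a conjugation $\rho_0(\lambda)=\exp E$, where
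$E$ lies in the nilradical of a Borel subalgebra containing $\tf$. For generic $X$
the element $X+E$ is conjugate to $X$. So we may take $g_k=\exp(X_k+E)$, where the
$X_k$ are generic and tend to $0$.

\begin{claim}\label{claim:dense}
The representation $s(g_k)$ is dense for all large $k$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:dense}]
Let $\h_k$ be the Lie algebra of the Zariski closure of the image of $s(g_k)$.
It is invariant under $\Ad\circ s(g_k)$. It contains the Lie algebra $\tf_k$ of the
Zariski closure of $\langle g_k\rangle$, which has dimension $n$ and is fixed
pointwise by $\Ad g_k$.

Suppose that the claim is false. Along a subsequence, $\h_k$ converges in a
Grassmannian to a proper subspace $\h\subset\g$, and $\tf_k$ converges to an
$n$-dimensional subspace $\tf_\infty\subset\h$. The space $\h$ is invariant under
$\Ad\circ\rho_0$, so it is a $\PSL$-submodule. The space $\tf_\infty$ is fixed
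pointwise by $\Ad\rho_0(\lambda)$. By dimension, it is the whole fixed space of this
element. Hence $\tf_\infty$ meets every non-zero submodule of $\g$ non-trivially.
Applied to a submodule complementary to $\h$, this is a contradiction.
\end{proof}

Fix a large $k$ and write $g_k=h\exp(X_0)h^{-1}$, with $X_0$ generic and $h\in H$.
For $X$ in a small closed ball $D\subset\tf_H$ centred at $X_0$, put
\[
\sigma_X=h^{-1}\,s\bigl(h\exp(X)h^{-1}\bigr)\,h .
\]
Then $\sigma_X(\lambda)=\exp X$, and $\sigma_X$ is dense by Lemma~\ref{lem:open}.
No root takes the value $1$ on $\exp X$, so its centralizer lies in the normalizer
of $T$. For $X=X_0$ the centralizer is $T$ itself. By continuity,
$\sigma_X(\mu)\in T_H$ for all $X\in D$. Thus $\sigma_X(\mu)=\exp U(X)$ for a $C^1$
map $U\colon D\to\tf_H$.

Given $p/q$, choose a point $\xi\in\Lambda$ nearest to $qX_0$. Since $X_0$ lies in
$\tf_c$, we have $\xi/q=X_0+O(1/q)$. If $p/q$ is non-zero and small enough, the map
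\[
X\mapsto\frac{\xi}{q}-\frac pq\,U(X)
\]
is therefore a contraction of $D$ into itself. At its fixed point we have
$\sigma_X(\mu^p\lambda^q)=\exp\xi=1$.
\end{proof}

The next proposition supplies the map $s$. Its proof follows the obstruction
argument of~\cite{HPS,MP2}.

\begin{proposition}\label{prop:regular}
Let $\rho\colon\Gamma_K\to\SL$ be $G$-regular.
If $\rho(\lambda)$ is parabolic, then $K$ has property $\PP(G)$.
If $\rho$ has values in $\SU$, then $K$ has property $\PP(G_c)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
Let $\rho_0\colon\Gamma_K\to G$ be the representation obtained from $\rho$ and
$\iota$. By Lemma~\ref{lem:cohomology} and \eqref{eq:exponents}, the group
$H^0(\partial M_K;\g)$ has dimension $n$, and the maps
\begin{equation}\label{eq:iso}
H^1(M_K;\g)\to H^1(\lambda;\g),\qquad H^2(M_K;\g)\to H^2(\partial M_K;\g)
\end{equation}
are isomorphisms.

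The scheme $\Hom(\Z^2,G)$ is smooth at the restriction of $\rho_0$ to
$\pi_1(\partial M_K)$. Indeed, duality gives $\dim H^1(\partial M_K;\g)=2n$, so the
Zariski tangent space $Z^1(\Z^2;\g)$ has dimension $\dim G+n$. On the other hand, a
commuting pair in $\SL$ is a limit of simultaneously diagonalizable pairs. So our
point lies in the closure of the set of conjugates of $T\times T$, which is
irreducible of dimension $\dim G+n$.

We now show that the morphism
\[
e\colon\Hom(\Gamma_K,G)\to G,\qquad\sigma\mapsto\sigma(\lambda),
\]
is smooth at $\rho_0$. Let $R'\to R$ be a surjection of local Artinian
$\C$-algebras with one-dimensional kernel. Let $\sigma\colon\Gamma_K\to G(R)$ be a
deformation of $\rho_0$, and let $g\in G(R')$ lift $\sigma(\lambda)$. The
obstruction to lifting $\sigma$ to $G(R')$ lies in $H^2(M_K;\g)$. Its restriction to
the boundary vanishes by the preceding paragraph, so it vanishes by \eqref{eq:iso}.
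The lifts of $\sigma$ then form a torsor under $Z^1(\Gamma_K;\g)$. This space maps
onto $Z^1(\langle\lambda\rangle;\g)$, by \eqref{eq:iso} and because coboundaries
extend. Hence some lift sends $\lambda$ to $g$. This is the infinitesimal criterion
for smoothness.

Therefore $e$ has a holomorphic local section through $\rho_0$. If $\rho$ is
unitary, then $e$ is defined over $\R$ for the compact real form of $G$, and
$\rho_0$ is a real point. So there is also a real analytic local section with values
in $\Hom(\Gamma_K,G_c)$. In both cases Proposition~\ref{prop:section} applies.
\end{proof}

\begin{cor}\label{cor:simple}
Hyperbolic knots have property $\PP(G)$. Non-trivial torus knots have property
$\PP(G_c)$.
\end{cor}

\begin{proof}
The first assertion follows from Theorem~\ref{thm:MP} and
Proposition~\ref{prop:regular}.

Let $K$ be a torus knot of type $(a,\pm b)$ with $a,b\ge2$. The quotient of
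$\Gamma_K$ by its centre is $\Z/a*\Z/b$. Generators $x$, $y$ of the two factors can
be chosen so that $\mu\mapsto xy$ and $\lambda\mapsto(xy)^{\mp ab}$. Send $x$ and
$y$ to rotations through $2\pi/a$ and $2\pi/b$. The trace of their product is a
non-constant function of the angle between the axes, so we can make $xy$ have
infinite order. The resulting representation in $\SO$ has dense image by
Remark~\ref{rem:so3}.

We regard $x$ and $y$ as elements of $G_c$ by means of $\iota$. The differential at
$(1,1)$ of the map
\[
G_c\times G_c\to G_c,\qquad(g,h)\mapsto gxg^{-1}hyh^{-1},
\]
has image $(1-\Ad x)\g_c+\Ad x\,(1-\Ad y)\g_c$ after right translation, where
$\g_c$ is the Lie algebra of $G_c$. The orthogonal complement of this image consists
of the vectors fixed by $x$ and $y$, and it is zero by \eqref{eq:exponents}. So the
map is a submersion at $(1,1)$. No eigenvalue of $\Ad(xy)$ other than $1$ is a root
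of unity, so $g\mapsto g^{\mp ab}$ is a local diffeomorphism at $xy$. Together these
two facts give the map $s$ required in Proposition~\ref{prop:section}.
\end{proof}

\subsection{On bending along a companion torus}\label{sec:bending}

The next proposition has no regularity hypothesis.

\begin{proposition}\label{prop:bending}
A satellite knot with winding number zero and trivial pattern knot has property
$\PP(G_c)$.
\end{proposition}

We begin with a lemma on compact groups. Let $S^1\subset\SO$ be the image of the
diagonal matrices of $\SU$, so that $\iota(S^1)\subset T_c$.

\begin{lemma}\label{lem:generate}
Suppose that $\gamma\in\SO$ does not normalize $S^1$. Then there is $t\in T_c$ such
that $\iota(\SO)$ and $t\,\iota(\gamma)\,t^{-1}$ generate a dense subgroup of $G_c$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:generate}]
Put $S=\iota(\SO)$ and $g=\iota(\gamma)$. Only countably many closed subgroups of
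$G_c$ contain $S$. Indeed, a compact Lie group has countably many conjugacy classes
of closed subgroups, see Palais~\cite{Pa}. The conjugates of a closed subgroup $L$
which contain $S$ are the stabilizers of the fixed points of $S$ on $G_c/L$. By
\eqref{eq:exponents}, the group $S$ fixes no non-zero tangent vector at such a
point. So these fixed points are isolated, and there are finitely many of them.

Suppose that the lemma is false. Then $T_c$ is covered by the countably many closed
real analytic sets $\{t\mid tgt^{-1}\in L\}$, where $L$ runs through the proper
closed subgroups containing $S$. By Baire's theorem one of these sets has an
interior point, and then it is all of $T_c$. For this $L$ we have
$tgt^{-1}g^{-1}\in L$ for all $t\in T_c$. Differentiating, we see that the
complexified Lie algebra $\mathfrak l$ of $L$ contains $(1-\Ad g)\tf$.

Since $\mathfrak l$ is a proper submodule of $\g$, there is a surjective module map
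$\g\to V_m$ which kills $\mathfrak l$, for some $m\ge1$. It sends $\tf$ onto the
zero weight line of $V_m$, so $\gamma$ fixes this line. The line is spanned by a
form whose zeros in $\C P^1$ are exactly $0$ and $\infty$. Hence $\gamma$ preserves
$\{0,\infty\}$ and normalizes $S^1$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bending}]
The $\SU$-representations which are diagonal on $\mu$ and $\lambda$ form a
semi-algebraic set. By Theorem~\ref{thm:Zentner}, evaluation at $\lambda$ maps this
set onto the diagonal circle. A surjective semi-algebraic map to a circle has a
continuous section over some arc. So there are a compact interval $I$ of positive
length, a continuous function $\alpha\colon I\to\R$ and representations
$\rho_\beta$ for $\beta\in I$ such that
\[
\rho_\beta(\mu)=\operatorname{diag}(e^{i\alpha(\beta)},e^{-i\alpha(\beta)}),\qquad
\rho_\beta(\lambda)=\operatorname{diag}(e^{i\beta},e^{-i\beta}).
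\]
We shrink $I$ so that $e^{2ik\beta}\ne1$ for $\beta\in I$ and $1\le k\le5$.

If $p/q$ is non-zero and small enough, the image of
$\beta\mapsto\beta+(p/q)\alpha(\beta)$ is an interval of length greater than
$2\pi/q$. Hence $\rho_\beta(\mu^p\lambda^q)=1$ for some $\beta\in I$. We use the
notation of Subsection~\ref{sec:satellite}. The abelian group $\rho_\beta(C)$ lies
in a maximal torus of $\SU$. After conjugating and projecting to $\SO$, we obtain
$\rho\colon\Gamma_K\to\SO$ such that
\[
\rho(\mu^p\lambda^q)=1,\qquad\rho(C)\subset S^1,\qquad
\rho(\lambda)^k\ne1\ \text{ for }1\le k\le5 .
\]

\begin{claim}\label{claim:B}
We have $\rho(\lambda_J)\ne1$, and some element of $\rho(B)$ does not normalize
$S^1$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:B}]
If $\rho(\lambda_J)=1$, then $\rho|_A$ factors through $\Gamma_{K_0}\cong\Z$, which
forces $\rho(\lambda)=1$. So $\rho(\lambda_J)\ne1$, and $\rho(B)$ is not abelian.
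The group $B$ is normally generated by $\mu_J$, and $\rho(\mu_J)\in S^1$. If
$\rho(B)$ normalized $S^1$, it would therefore lie in $S^1$ and be abelian.
\end{proof}

\begin{claim}\label{claim:A}
The group $\rho(A)$ is dense in $\SO$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:A}]
Suppose not. The order of $\rho(\lambda)$ is greater than five, so
Remark~\ref{rem:so3} shows that $\rho(A)$ normalizes some circle subgroup $Z$.
Since $w=0$, both $\lambda$ and $\mu_J$ lie in $[A,A]$ by \eqref{eq:homology}.
Hence $\rho(\lambda)$ and $\rho(\mu_J)$ lie in $Z$, and $\rho(A)$ is not abelian.
The element $\rho(\mu)$ commutes with $\rho(\lambda)$, whose order is greater than
two, so it also lies in $Z$.

As $A$ is normally generated by $\mu$ and $\lambda_J$, it follows that
$\rho(\lambda_J)\notin Z$. Thus $Z\ne S^1$, and
$\rho(\mu_J)\in Z\cap S^1=\{1\}$. Then $\rho(B)$ is trivial, which contradicts
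Claim~\ref{claim:B}.
\end{proof}

Every $t\in T_c$ commutes with $\iota\rho(C)$. So we can define a representation
$\rho_t$ of $\Gamma_K=A*_CB$ in $G_c$ by
\[
\rho_t(a)=\iota\rho(a)\quad(a\in A),\qquad
\rho_t(b)=t\,\iota\rho(b)\,t^{-1}\quad(b\in B).
\]
By the two claims and Lemma~\ref{lem:generate}, some $\rho_t$ is dense. The elements
$\mu$ and $\lambda$ belong to $A$. Hence $\rho_t(\mu^p\lambda^q)=1$, and a conjugate
of $\rho_t$ sends $\mu$ and $\lambda$ into $T_c$.
\end{proof}

\subsection{Dense representations for all non-trivial knots}

\begin{theorem}\label{thm:main}
Let $K$ be a non-trivial knot in $S^3$ and $G$ a connected complex semisimple group
of adjoint type. Then $K$ has property $\PP(G)$. In particular, there is
$\epsilon=\epsilon(K,G)>0$ such that $\pi_1(S^3_r(K))$ has a Zariski dense
representation in $G$ for every $r\in\Q$ with $0<|r|<\epsilon$.
\end{theorem}

One cannot take the full range $|r|\le2$ of~\cite{KM} here, because the Poincar\'e
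sphere is obtained by a surgery of slope $\pm1$ on a trefoil.

\begin{cor}\label{cor:reductive}
The group of a non-trivial knot in $S^3$ has a Zariski dense representation in every
connected complex reductive group.
\end{cor}

\begin{proof}
Let $G'$ be such a group, $G$ its adjoint group and $Z$ the torus $G'/[G',G']$.
Take a dense representation of $\Gamma_K$ in $G$, and a representation in $Z$ which
sends $\mu$ to a generator of a Zariski dense cyclic subgroup. The Zariski closure
of the image of their product maps onto both factors, and its commutator subgroup is
$G\times1$. So it is $G\times Z$.

The map $G'\to G\times Z$ is onto and has a finite central kernel $F$. Since
$H^2(\Gamma_K;F)=0$, the representation lifts to $G'$. The Zariski closure of the
image of the lift has full dimension, so it is $G'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

It remains to reduce an arbitrary knot to the three kinds already treated.

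\begin{lemma}\label{lem:transfer}
Let $K$ be a satellite knot with companion $J$, pattern knot $K_0$ and winding
number $w$.
\begin{enumerate}
\item If $K_0$ has property $\PP(H)$, then so has $K$.
\item If $w\ne0$ and $J$ has property $\PP(H)$, then so has $K$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
For (1), we compose with the epimorphism \eqref{eq:pinch}.

For (2), let $p/q$ be non-zero and small, and put $d=\gcd(p,w^2q)$. Take a dense
representation $\rho\colon B\to H$ given by property $\PP(H)$ for the slope
$p/(w^2q)$ on $J$. Its restriction to $C$ has values in $T_H$ and factors through
the infinite cyclic quotient of $C$ by this slope. Hence there is $X\in\tf_H$ with
\[
\rho(\mu_J)=\exp\Bigl(\frac{w^2q}{d}X\Bigr),\qquad
\rho(\lambda_J)=\exp\Bigl(-\frac pdX\Bigr).
\]
Define an abelian representation of $A$ by $\mu\mapsto\exp((wq/d)X)$ and
$\lambda_J\mapsto\rho(\lambda_J)$. By \eqref{eq:homology}, it agrees with $\rho$ on
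$C$ and sends $\lambda$ to $\exp(-(wp/d)X)$. We obtain a dense representation of
$\Gamma_K$ which kills $\mu^p\lambda^q$ and sends $\mu$ and $\lambda$ into $T_H$.
\end{proof}

\begin{proposition}\label{prop:reduction}
If all hyperbolic knots have property $\PP(H)$, then all non-trivial knots have it.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Suppose that some non-trivial knot fails to have the property, and choose such a
knot $K$ of least genus. By the hypothesis and Corollary~\ref{cor:simple}, it is a
satellite.

If its pattern knot $K_0$ is non-trivial, then $K_0$ is again a counterexample of
least genus, by Lemma~\ref{lem:transfer}(1) and \eqref{eq:genus}. In that case we
replace $K$ by $K_0$ and repeat. This process stops by Lemma~\ref{lem:chain}. So we
may assume that $K_0$ is trivial.

Proposition~\ref{prop:bending} now shows that $w\ne0$. By \eqref{eq:genus} the
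non-trivial knot $J$ has smaller genus than $K$, so it has property $\PP(H)$. Then
$K$ has it too by Lemma~\ref{lem:transfer}(2), which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Corollary~\ref{cor:simple} with Proposition~\ref{prop:reduction} for $H=G$.
\end{proof}

\section{On dense representations in compact groups}\label{sec:compact}

We have proved property $\PP(G_c)$ for torus knots and for the satellites in
Proposition~\ref{prop:bending}. The latter include the untwisted Whitehead doubles
of all non-trivial knots. Lemma~\ref{lem:transfer} passes the property on to further
satellites. By Proposition~\ref{prop:reduction}, the general case would follow from
that of hyperbolic knots, which we leave open. In this section we give two
sufficient conditions.

\subsection{On representations near a bifurcation point}

Let $\Delta_K(t)$ be the symmetric Alexander polynomial. Let $\varphi_z$ be the
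abelian representation with $\varphi_z(\mu)=\operatorname{diag}(e^z,e^{-z})$.
A non-resonance condition like the one below appears in Heusener and
Medjerab~\cite{HM} for $\mathrm{SL}_n(\C)$.

\begin{proposition}\label{prop:bifurcation}
Let $\zeta=e^{2z_0}$ be a simple root of $\Delta_K(t)$ with $|\zeta|=1$. Suppose that
$\zeta^k\ne1$ and $\Delta_K(\zeta^k)\ne0$ for $2\le k\le\max_i m_i$. Then $K$ has
property $\PP(G_c)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:bifurcation}]
By Frohman and Klassen~\cite{FK}, the representation $\varphi_{z_0}$ is a limit of
irreducible $\SU$-representations. By the curve selection lemma there is a real
analytic path $\rho_s$ of $\SU$-representations, irreducible for $s>0$, with
$\rho_0=\varphi_{z_0}$. We show that some $\rho_s$ is $G$-regular.

Fix $m$ with $1\le m\le\max_i m_i$ and let $s>0$ be small. Since $\zeta^k\ne1$ for
$1\le k\le m$, the vectors of $V_m$ fixed by $\rho_s(\mu)$ form a line. It is
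spanned by $P=Q^m$, where the zeros of the quadratic form $Q$ are the fixed points
of $\rho_s(\mu)$. If $P$ were fixed by $\Gamma_K$, then the image of $\rho_s$ would
normalize the circle through $\rho_s(\mu)$. It would then be abelian, because $\mu$
is a normal generator. Hence $H^0(M_K;V_m)$ and $H_0(M_K;V_m)$ vanish. By duality,
the class of $P\otimes[\partial M_K]$ in $H_2(M_K;V_m)$ is non-zero.

Wada's twisted Alexander invariant~\cite{Wa} of $V_m$, computed from a Wirtinger
presentation, has the form
\[
W_s(t)=\frac{D_s(t)}{\det\bigl(t\rho_s(\mu)-1\mid V_m\bigr)} .
\]
The Laurent polynomial $D_s$ depends continuously on $s$. For $s=0$, the module
$V_m$ splits into lines. So, up to a factor $\pm t^j$,
\[
D_0(t)=\prod_{k=-m}^m\Delta_K(t\zeta^k).
\]
For $m=1$ this is the product which appears in~\cite{Y}. By our hypotheses, $D_0$
has a zero of order exactly two at $t=1$. The denominator of $W_s$ has a simple zero
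there. Thus, for small $s>0$, the function $W_s$ is non-zero and has order at most
one at $t=1$.

Put $\mathcal H_i=H_i(M_K;V_m\otimes\C[t^{\pm1}])$. Since $W_s\ne0$, we have
$\mathcal H_2=0$, and $W_s$ is the quotient of the orders of the torsion modules
$\mathcal H_1$ and $\mathcal H_0$, see Kirk and Livingston~\cite{KL}. The module
$\mathcal H_0$ has no $(t-1)$-torsion because $H_0(M_K;V_m)=0$. So the
$(t-1)$-primary part of $\mathcal H_1$ has dimension at most one, and there is an
exact sequence
\[
0\to H_2(M_K;V_m)\to\mathcal H_1\xrightarrow{\ t-1\ }\mathcal H_1\to
H_1(M_K;V_m)\to0 .
\]
The first group is non-zero, so the primary part has dimension exactly one.
Therefore the composite $H_2(M_K;V_m)\to\mathcal H_1\to H_1(M_K;V_m)$ is an
isomorphism of lines. It sends the class of $P\otimes[\partial M_K]$ to the class of
$\pm P\otimes\lambda$, as one sees from the boundary of the $2$-cell of the torus.
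Hence $H^1(M_K;V_m)\to H^1(\lambda;V_m)$ is injective for all small $s>0$.

Suppose that the trace of $\rho_s(\lambda)$ is constant. Then $\rho_s(\lambda)=1$
for all $s$. By the case $m=1$, every tangent vector to the path with $s>0$ small is
a coboundary. So the character of $\rho_s$ is constant, which is absurd. Thus
$\rho_s(\lambda)$ has infinite order for some arbitrarily small $s$. For such $s$
the image of $\rho_s$ is dense by Remark~\ref{rem:so3}, and $\rho_s$ is $G$-regular.
Proposition~\ref{prop:regular} completes the proof.
\end{proof}

\begin{remark}
The hypotheses hold for every $G$ if $\Delta_K$ is irreducible over $\Q$, is not
cyclotomic and has a root $\zeta$ on the unit circle. Indeed, the logarithmic height
of $\zeta^k$ is $k$ times that of $\zeta$, which is positive. So $\zeta^k$ is not a
Galois conjugate of $\zeta$ for $k\ge2$.
\end{remark}

\begin{remark}
The proof shows that $D_s$ has a zero of order exactly two at $t=1$ for all small
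$s\ge0$. Consequently
\[
\lim_{s\to0}\,\lim_{t\to1}\frac{W_s(t)}{t-1}
=\pm\frac{\bigl(\zeta\Delta_K'(\zeta)\bigr)^2}{\zeta+\zeta^{-1}-2}\,
\prod_{k=2}^m\frac{\Delta_K(\zeta^k)^2}{\zeta^k+\zeta^{-k}-2}.
\]
For $m=1$ this is the limit value of the non-acyclic Reidemeister torsion obtained
in~\cite{Y}.
\end{remark}

\subsection{On unitary characters in the canonical component}

\begin{proposition}\label{prop:canonical}
Let $K$ be hyperbolic, and let $X_0$ be a component of its $\SL$-character variety
which contains the character of a lift of the holonomy. If $X_0$ contains infinitely
many $\SU$-characters, then $K$ has property $\PP(G_c)$ for every $G$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:canonical}]
Let $\rho$ be Zariski dense, with $\rho(\lambda)$ of infinite order. The exact
sequence of the pair $(M_K,\lambda)$ shows that $\dim H^1(M_K,\lambda;V_m)\ge1$,
with equality exactly when $\rho$ is $(\lambda,m)$-regular. The variety $X_0$ is a
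curve on which the trace of $\lambda$ is not constant, see Culler and
Shalen~\cite{CS}. By Theorem~\ref{thm:MP} and upper semicontinuity, the above
dimension is at most one for all exponents $m$, outside a finite subset of $X_0$.

The $\SU$-characters in $X_0$ form an infinite semi-algebraic set, so the trace of
$\lambda$ takes an interval of values on them. Hence $\rho(\lambda)$ has infinite
order for infinitely many of them. By Remark~\ref{rem:so3} one of these is
$G$-regular, and Proposition~\ref{prop:regular} applies.
\end{proof}

\section{On finite quotients and links}\label{sec:finite}

\subsection{On finite simple quotients of knot groups}

Let $\mathcal G$ be a simply connected Chevalley group scheme with irreducible root
system. We use the strong approximation theorem of Weisfeiler~\cite{We} in the
following form. Let $F$ be a number field, and let a finitely generated subgroup of
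$\mathcal G(F)$ be Zariski dense in $\mathcal G(\C)$. Then, for all but finitely many
primes $\mathfrak p$ of $F$ with $F_{\mathfrak p}=\Q_p$, it is a dense subgroup of
$\mathcal G(\Z_p)$.

\begin{cor}\label{cor:finite}
Let $K$ be a non-trivial knot in $S^3$. For a set of primes $p$ of positive density,
$\Gamma_K$ maps onto $\mathcal G(\Z/p^k)$ for all $k\ge1$. In particular $\Gamma_K$
has infinitely many finite simple quotients of each Chevalley type.
\end{cor}

\begin{proof}
Corollary~\ref{cor:reductive} gives a Zariski dense representation in
$\mathcal G(\C)$. Density is an open condition, by Lemma~\ref{lem:open} applied to
the adjoint group. The variety $\Hom(\Gamma_K,\mathcal G)$ is defined over $\Q$, so
its algebraic points are dense in its complex points. Hence there is a Zariski dense
representation with values in $\mathcal G(F)$ for some number field $F$. We apply
strong approximation at the primes which split completely in $F$. They have positive
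density by Chebotarev's theorem.
\end{proof}

For hyperbolic manifolds and type $A_1$, quotients of this kind were obtained by
Long and Reid~\cite{LR}.

\subsection{On link groups}

\begin{cor}
Corollaries~\ref{cor:reductive} and~\ref{cor:finite} hold for the group of every link
in $S^3$ other than the unknot and the Hopf link.
\end{cor}

\begin{proof}
It is enough to map the link group onto the group of a non-trivial knot. Deleting a
component gives an epimorphism of link groups, and so does a surgery of slope $1/k$
on an unknotted component. In particular we may assume that all components are
unknotted.

Suppose first that there are two components. If the link is split, then its group is
free of rank two and maps onto the trefoil group. Otherwise, as the link is not the
Hopf link, the first component has wrapping number at least two in the solid torus
complementary to the second. By Kouno, Motegi and Shibuya~\cite{KMS} and
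Mathieu~\cite{Ma}, a surgery of slope $1/k$ with $|k|\ge2$ on the second component
then turns the first into a non-trivial knot.

If there are more components, we keep three of them. If some pair among these is not
a Hopf link, we are done. Otherwise all their linking numbers are $\pm1$. A surgery
of slope $1/3$ on the third component then changes the linking number of the first
two by $\pm3$. The result is a two-component link other than the Hopf link.
\end{proof}

The two excluded links have abelian groups, so the conclusions fail for them.

\end{document}
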